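\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Ideals of Small Class, Ado's Theorem\\ and Affine Models for Infra-Solvmanifolds}
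\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a real or complex Lie algebra of dimension $n$ has a faithful representation of dimension $\exp(O(n^{2/3}\log n))$. The same bound holds for integral representations of torsion-free virtually polycyclic groups of rank $n$, and for the dimension of a complete affine manifold homotopy equivalent to a given compact infra-solvmanifold of dimension $n$. These results follow from a structure theorem: every nilpotent Lie algebra of dimension $n$ in characteristic zero has a characteristic ideal whose class and codimension are both $O(n^{2/3})$. The ideal is obtained from a variational problem on filtrations.
\end{abstract}

\section{Introduction}

The fundamental group $\Gamma$ of a compact infra-solvmanifold is torsion-free and virtually polycyclic, and it determines the manifold up to diffeomorphism. In \cite{Baues} this is explained by a canonical affine action of $\Gamma$ on a simply connected nilpotent Lie group $U$, the unipotent radical of the algebraic hull of $\Gamma$. The dimension of $U$ equals the rank of $\Gamma$.

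It is natural to ask what it costs to replace $U$ by a vector space. Milnor \cite{Milnor} proved that $\Gamma$ acts freely and properly discontinuously by affine maps on some $\bbR^N$, and he asked whether $N$ can be the rank of $\Gamma$. Benoist \cite{Benoist} showed that it cannot, even for nilpotent groups; see also \cite{BG}. The remaining problem is to estimate $N$. Its algebraic core is the size of the representation in Ado's theorem.

\paragraph{The invariant $\mu$}
For a finite-dimensional Lie algebra $\fg$, let $\mu(\fg)$ be the least dimension of a faithful representation. For nilpotent $\fg$ of dimension $n$, Burde \cite{Burde} derived the estimate $\mu(\fg)\le 3\cdot 2^n/\sqrt n$ from a construction of Birkhoff \cite{Birkhoff}. Burde and Moens \cite{BM} extended it to all complex Lie algebras, up to an additive term $n$. Better bounds are known under additional hypotheses, such as bounded class or the existence of a suitable grading or ideal \cite{BM,Moens}. The general bounds that we have found in the literature are all exponential in $n$.

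\paragraph{Main results}
We prove:

\begin{theorem}\label{ado}
There is an absolute constant $C$ with the following property. If $\fg$ is a real or complex Lie algebra of dimension $n\ge2$, or a nilpotent Lie algebra of dimension $n\ge 2$ over any field of characteristic zero, then
\[ \mu(\fg)\le \exp\bigl(C\,n^{2/3}\log n\bigr). \]
\end{theorem}

The construction is equivariant under automorphisms, so it applies to algebraic hulls. This gives quantitative forms of the theorem of Auslander and Swan \cite{Auslander,Swan} and of the theorem of Milnor.

\begin{theorem}\label{groups}
Let $\Gamma$ be a torsion-free virtually polycyclic group of rank $n\ge2$. Then there is $N\le\exp(Cn^{2/3}\log n)$, with $C$ absolute, such that
\begin{itemize}
\item[i)] $\Gamma$ embeds in $\GL_N(\bbZ)$,
\item[ii)] $\Gamma$ acts freely and properly discontinuously by affine maps on $\bbR^{N-1}$.
\end{itemize}
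The quotient in ii) is a vector bundle over the compact infra-solvmanifold with fundamental group $\Gamma$.
\end{theorem}

Both theorems rest on a statement about the structure of nilpotent Lie algebras. We call an ideal of $\fg$ \emph{characteristic} if it is invariant under the algebraic group $\Aut(\fg)$. Such an ideal is also invariant under all derivations.

\begin{theorem}\label{ideals}
Let $\fg$ be a nilpotent Lie algebra of dimension $n\ge1$ over a field of characteristic zero, and let $m\ge\sqrt n$ be a real number. Then $\fg$ has a characteristic ideal of nilpotency class at most $43\,m$ and codimension at most $1000\,n/\sqrt m$.
\end{theorem}

\begin{corollary}\label{twothirds}
There is a characteristic ideal of class at most $43\,n^{2/3}$ and codimension at most $1000\,n^{2/3}$.
\end{corollary}

We have not tried to optimize the constants. We do not determine the true order of growth of $\mu$, and we do not know whether the exponent $2/3$ in Corollary~\ref{twothirds} is sharp. It cannot be lowered below $1/2$, see Remark~\ref{sharp}.

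The lower central series does not yield Theorem~\ref{ideals}, since almost all of $\fg$ may lie in its first few layers. We choose instead the real filtration which maximizes a logarithmic function of the weights of $\fg$, minus a quadratic penalty. The associated graded Lie algebra then degenerates to a solution of a moment map equation. For this particular function the equation implies that elements of small weight nearly commute with each other's adjoints (Proposition~\ref{upper}). On the other hand, a large orthonormal family of operators which raise a grading cannot have this property (Proposition~\ref{lower}). Hence few weights are small.

\paragraph{Some historical remarks}
Truncating the enveloping algebra by weight goes back to Birkhoff \cite{Birkhoff}. That an ideal of small class and small codimension leads to a small representation was observed by Burde and Moens \cite{BM,Moens}, and Proposition~\ref{pbw} is a version of their argument. The reduction to the nilpotent case is due to Neretin \cite{Neretin}.

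Optimal filtrations and their relation to moment maps come from Kempf \cite{Kempf}, Kempf and Ness \cite{KN} and Ness \cite{Ness}. The convexity argument in \S\ref{balanced} is standard, compare \cite{KLM}. Heber \cite{Heber} and Lauret \cite{Lauret} applied such methods to nilpotent Lie brackets in their work on Einstein solvmanifolds, where identities like \eqref{bochner} also occur. For a single operator, Proposition~\ref{lower} is essentially Henrici's bound on the departure from normality \cite{Henrici}. The monotone weight in its proof is modelled on interaction Morawetz estimates \cite{CKSTT}. The choice of the functional, the two commutator estimates and their combination appear to be new.

\paragraph{Arrangement of the paper}
In \S2 we construct the optimal filtration and its degeneration. In \S3 we prove the two commutator estimates, and in \S4 we deduce Theorem~\ref{ideals}. Theorems~\ref{ado} and~\ref{groups} are derived in \S5.

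\section{Filtrations and moment maps}

In this section and the next, $E$ is a finite-dimensional complex vector space.

\subsection{Weights}

A \emph{grading} of $E$ is a diagonalizable endomorphism $D$ with real eigenvalues. Its eigenspaces $E_\lambda$ define a \emph{filtration} $F$, given by $F^\alpha=\bigoplus_{\lambda\ge\alpha}E_\lambda$. The number $\|F\|^2=\tr D^2$ depends only on $F$. Any two filtrations can be defined by gradings which are diagonal in a common basis.

The \emph{weight} of $0\ne x\in\End(E)$ is the largest $a$ such that $xF^\alpha\subseteq F^{\alpha+a}$ for all $\alpha$, and $0$ has weight $+\infty$. The \emph{weights} $w_1\le\dots\le w_s$ of an $s$-dimensional subspace $\fs\subseteq\End(E)$ are defined by
\[ \#\{i \mid w_i\ge a\}=\dim\{x\in\fs\mid x\text{ has weight}\ge a\}. \]
We write $\deg_D\fs$ for their sum.

Put $\End(E)_a=\{x\mid [D,x]=ax\}$. Let $\fs_a\subseteq\End(E)_a$ consist of the degree $a$ components of the elements of $\fs$ of weight at least $a$. Its dimension is the multiplicity of the weight $a$. The space $\gr\fs=\bigoplus_a\fs_a$ is the limit of $e^{-tD}\fs\, e^{tD}$ in the Grassmannian as $t\to\infty$. In particular, if $\fs$ is a Lie algebra of nilpotent endomorphisms, then so is $\gr\fs$.

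\begin{lemma}\label{weights}
Let $D$ be diagonal in a basis of $E$, with eigenvalues $\alpha=(\alpha_i)$.
\begin{itemize}
\item[i)] Each $w_r$ is an upper semicontinuous function of the basis and of $\alpha$.
\item[ii)] For a fixed basis, $w_1+\dots+w_r$ is a concave function of $\alpha$.
\item[iii)] Let $\xi$ be a grading which commutes with $D$. For small $\varepsilon>0$, the weights of $\fs$ for $D+\varepsilon\xi$ are the numbers $a+\varepsilon\eta$, where $a$ runs through the distinct weights of $\fs$ for $D$, and $\eta$ runs through the weights of $\fs_a$ for $\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
Assign the weight $\alpha_i-\alpha_j$ to the matrix coefficient $x\mapsto x_{ij}$. Then $\#\{r\mid w_r<a\}$ is the rank, on $\fs$, of the coefficients of weight less than $a$. This rank cannot drop under a small perturbation, which proves i). It also follows that $w_1+\dots+w_r$ is the least total weight of $r$ coefficients which are linearly independent on $\fs$. A minimum of linear functions is concave, which proves ii).

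For iii), diagonalize $D$ and $\xi$ simultaneously. For small $\varepsilon$, the coefficients are ordered lexicographically, first by $D$-weight and then by $\xi$-weight. Choose bases of the $\fs_a$ adapted to their $\xi$-filtrations and lift them to elements of $\fs$ of weight $a$. The lexicographic leading terms of these lifts are linearly independent and have the stated weights.
\end{proof}

\subsection{The optimal filtration}\label{optimal}

Let $\fg\subseteq\End(E)$ be a Lie algebra of nilpotent endomorphisms. Fix positive real numbers $n,d,\tau$ with $\dim\fg\le n$ and $\dim E\le d$, and put $\kappa=n/d$. Define
\[ f(w)=2\log\bigl(1+\sqrt{w/\tau}\bigr)\quad(w\ge0),\qquad f(w)=-\infty\quad(w<0). \]
On $[0,\infty)$ this function is increasing and concave. For $w>0$ its derivative is
\[ p(w)=\frac1{u(w)},\qquad\text{where}\quad u(w)=w+\sqrt{\tau w}. \]
For a filtration $F$ of $E$, with respect to which $\fg$ has weights $w_i$, put
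\[ \Psi(F)=\sum_i f(w_i)-\frac\kappa2\,\|F\|^2 . \]

\begin{proposition}\label{maximum}
The function $\Psi$ attains its maximum at a unique filtration $F$. All weights of $\fg$ for $F$ are positive. If $D$ is a grading which defines $F$, and $\xi$ is a grading which commutes with $D$, then
\begin{equation}\label{semistable}
 \sum_a p(a)\deg_\xi\fg_a\le\kappa\tr(D\xi).
\end{equation}
\end{proposition}

\begin{proof}
Fix a Hermitian metric. Every filtration is given by an orthonormal basis and a vector $\alpha$ of eigenvalues. The function $\Psi$ vanishes at $\alpha=0$. It is upper semicontinuous by Lemma~\ref{weights} i), and it tends to $-\infty$ uniformly as $\|\alpha\|\to\infty$. So the maximum is attained, and the weights there are nonnegative.

Suppose that two distinct filtrations are maximizers, with weights $w_i$ and $w_i'$. Diagonalize them in a common basis, and let $w_i''$ be the weights for the mean of the two gradings. By Lemma~\ref{weights} ii), the partial sums of $(w_i'')$ dominate those of $((w_i+w_i')/2)$. Since $f$ is increasing and concave, the weak majorization inequality gives
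\[ \sum_i f(w_i'')\ge\sum_i f\Bigl(\frac{w_i+w_i'}2\Bigr)\ge\frac12\sum_i\bigl(f(w_i)+f(w_i')\bigr). \]
The penalty is strictly convex in $\alpha$, so the mean has a larger value of $\Psi$. This contradiction proves uniqueness.

The Lie algebra $\fg_0$ preserves every $E_\lambda$ and consists of nilpotent endomorphisms. By Engel's theorem there is a grading $\xi$, commuting with $D$, for which all weights of $\fg_0$ are positive. Suppose that $\fg_0\ne0$, and replace $D$ by $D+\varepsilon\xi$. By Lemma~\ref{weights} iii), the zero weights contribute a gain of order $\sqrt\varepsilon$ to $\Psi$, while all other terms change by $O(\varepsilon)$. This is impossible, so $\fg_0=0$.

Finally, \eqref{semistable} says that the right derivative of $\Psi$ along $D+\varepsilon\xi$ is nonpositive at $\varepsilon=0$.
\end{proof}

We call $F$ the \emph{optimal filtration} for the parameters $(n,d,\tau)$. The function $\Psi$ is defined in terms of dimensions of subspaces only. By uniqueness, $F$ is therefore invariant under every bijection of $E$ which normalizes $\fg$ and is semilinear with respect to some field automorphism of $\bbC$.

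\subsection{Balanced degenerations}\label{balanced}

Choose a grading $D$ which defines the optimal filtration, and a Hermitian metric on $E$ for which $D$ is self-adjoint. We equip $\End(E)$ with the inner product $\langle x,y\rangle=\tr(xy^*)$. All norms of operators are taken with respect to it.

\begin{proposition}\label{moment}
There is a Lie algebra $\fh\subseteq\End(E)$ with an orthonormal basis $(x_i)$ such that $[D,x_i]=w_ix_i$, where the $w_i$ are the weights of $\fg$, and
\begin{equation}\label{mom}
 \sum_i p(w_i)\,[x_i,x_i^*]=\kappa D .
\end{equation}
Moreover, $\tr D^2\le d$.
\end{proposition}

\begin{proof}
Let $L=\prod_\lambda\GL(E_\lambda)$. It acts on each $\End(E)_a$ by conjugation. Let $\omega_a$ be a nonzero vector in the top exterior power of $\fg_a$. For $g\in L$ put
\[ \phi(g)=\sum_a p(a)\log\|g\omega_a\|-\kappa\sum_\lambda\lambda\log|\det(g|_{E_\lambda})| . \]
This is a smooth function on the symmetric space $X=L_0\backslash L$, where $L_0$ is the group of unitary elements of $L$. For self-adjoint $\xi$ commuting with $D$, the curve $t\mapsto L_0e^{t\xi}g$ is a geodesic of speed $\|\xi\|$, and $\phi$ is convex along it. Its derivative at $t=0$ is $\tr\bigl(\xi(\Phi(g)-\kappa D)\bigr)$, where
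\[ \Phi(g)=\sum_a p(a)\sum_x[x,x^*] \]
and $x$ runs through an orthonormal basis of $g\fg_ag^{-1}$.

The least $\xi$-weight which occurs in $\omega_a$ is $\deg_\xi\fg_a$. So the derivative of $\phi(e^{-t\xi})$ increases, as $t\to\infty$, to the limit
\[ \kappa\tr(D\xi)-\sum_a p(a)\deg_\xi\fg_a , \]
which is nonnegative by \eqref{semistable}. Let $\varepsilon>0$. By convexity and compactness of the unit sphere, there is $t_0$ such that this derivative exceeds $-\varepsilon/2$ whenever $t\ge t_0$ and $\|\xi\|=1$. Hence $\phi$ plus $\varepsilon$ times the distance from the base point is proper and bounded below on $X$. At a minimum $g$ of this sum the gradient of $\phi$ has norm at most $\varepsilon$, that is, $\|\Phi(g)-\kappa D\|\le\varepsilon$.

Let $\varepsilon\to0$, and pass to a subsequence along which each $g\fg_ag^{-1}$ converges to a subspace $\fh_a\subseteq\End(E)_a$. Then $\fh=\bigoplus_a\fh_a$ is a Lie algebra which satisfies \eqref{mom}.

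Since $\tr([x_i,x_i^*]D)=\langle[D,x_i],x_i\rangle=w_i$, equation \eqref{mom} gives
\[ \kappa\tr D^2=\sum_i p(w_i)w_i\le n . \]
Thus $\tr D^2\le d$.
\end{proof}

\section{Two commutator estimates}

For an orthonormal family $(x_i)_{i\in I}$ in $\End(E)$ we put
\[ K(I)=\sum_{i,j\in I}\|[x_i^*,x_j]\|^2 . \]
The adjoint of $\ad x$ is $\ad x^*$. Therefore, for all $x,y\in\End(E)$,
\begin{equation}\label{bochner}
 \|[x^*,y]\|^2-\|[x,y]\|^2=\bigl\langle[[x,x^*],y],y\bigr\rangle=\tr\bigl([x,x^*][y,y^*]\bigr).
\end{equation}

\subsection{An upper bound for elements of small weight}

The following estimate uses that $\fh$ is closed under brackets and that $u=1/p$ is subadditive.

\begin{proposition}\label{upper}
Let $(x_i)$ be as in Proposition~\ref{moment}. Let $0<t\le\tau$ and $I=\{i\mid t/2<w_i\le t\}$. Then
\[ K(I)\le 32\,\tau t\,\frac{n^2}{d} . \]
\end{proposition}

\begin{proof}
Write $p_i=p(w_i)$ and $u_i=u(w_i)$. Summing \eqref{bochner} and using \eqref{mom}, we obtain
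\begin{equation}\label{sum}
 \sum_{i,k}p_ip_k\bigl(\|[x_i^*,x_k]\|^2-\|[x_i,x_k]\|^2\bigr)=\kappa^2\tr D^2\le\frac{n^2}d .
\end{equation}
Let $c_{ij}^k=\langle[x_i,x_j],x_k\rangle$ be the structure constants of $\fh$. They vanish unless $w_k=w_i+w_j$.

The spaces $\fh$ and $\fh^*=\{x^*\mid x\in\fh\}$ are orthogonal, since their weights have opposite signs. We have $\langle[x_i^*,x_k],x_j\rangle=\overline{c_{ij}^k}$ and $[x_i^*,x_k]^*=[x_k^*,x_i]$. Hence
\begin{equation}\label{split}
 \|[x_i^*,x_k]\|^2=r_{ik}+\sum_j|c_{ij}^k|^2+\sum_j|c_{kj}^i|^2 ,
\end{equation}
where $r_{ik}\ge0$ is the squared norm of the component orthogonal to $\fh\oplus\fh^*$. Insert this into \eqref{sum} and use that $|c_{ij}^k|$ is symmetric in $i,j$. The coefficient of $|c_{ij}^k|^2$ becomes $(p_i+p_j)p_k-p_ip_j$, and we get
\begin{equation}\label{positive}
 \sum_{i,k}p_ip_k\,r_{ik}+\sum_{i,j,k}p_ip_jp_k\,(u_i+u_j-u_k)\,|c_{ij}^k|^2\le\frac{n^2}d .
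\end{equation}
If $c_{ij}^k\ne0$, then
\[ u_i+u_j-u_k=\sqrt\tau\,\bigl(\sqrt{w_i}+\sqrt{w_j}-\sqrt{w_i+w_j}\bigr)\ge0 . \]
So every term in \eqref{positive} is nonnegative.

Now let $i,k\in I$ and $c_{ij}^k\ne0$. Then $w_j<t/2<w_i$, so that $\sqrt{w_i+w_j}-\sqrt{w_i}\le\frac12\sqrt{w_j}$. Since also $w_j\le\tau$, we find
\[ u_i+u_j-u_k\ge\tfrac12\sqrt{\tau w_j}\ge\tfrac14u_j . \]
For $i,k\in I$ we have $p_ip_k\ge1/(4\tau t)$. Keeping only these indices in \eqref{positive} yields
\[ \sum_{i,k\in I}r_{ik}+\frac14\sum_{i,k\in I}\sum_j|c_{ij}^k|^2\le4\tau t\,\frac{n^2}d . \]
By \eqref{split}, $K(I)$ is at most $8$ times the left hand side.
\end{proof}

\subsection{A lower bound for raising operators}

The second estimate does not involve a Lie algebra.

\begin{proposition}\label{lower}
Let $E$ be a Hermitian space of dimension at most $d$, let $D$ be self-adjoint, and let $t>0$. Let $x_1,\dots,x_N$ be orthonormal in $\End(E)$, with $[D,x_i]=w_ix_i$ and $t/2<w_i\le t$. Put $K=\sum_{i,j}\|[x_i^*,x_j]\|^2$. Then
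\[ N^2\le32\,\sqrt{Kd}\;(N+d). \]
\end{proposition}

We fix some notation for the proof. We may assume that $N\ge1$ and, after rescaling $D$, that $1<w_i\le2$. The operators
\[ A=\sum_ix_ix_i^*,\qquad B=\sum_ix_i^*x_i \]
are positive semidefinite and commute with $D$. Replacing $(x_i,D)$ by $(x_i^*,-D)$ exchanges $A$ and $B$ and preserves $K$. So we may also assume that $\|B\|\le\|A\|$. Since $\tr A=N$, and by \eqref{bochner},
\begin{equation}\label{basic}
 \|A\|^2\ge\frac{N^2}d,\qquad \|A-B\|^2+\sum_{i,j}\|[x_i,x_j]\|^2=K .
\end{equation}

For $r\in\bbZ$ let $P_r$ be the spectral projection of $D$ for the interval $[r,r+1)$, and put $R_r=P_{r-2}+P_{r-1}$. For $Y\in\End(E)$ define an $N\times N$ matrix $G(Y)$ by
\[ G(Y)_{ij}=\tr(x_i^*Yx_j). \]
The map $G$ is linear, it preserves positive semidefiniteness, and $G(1)$ is the identity matrix. We estimate the quantity
\[ \Omega=\sum_r\tr\bigl(G(P_rA)\,G(R_r)\bigr) \]
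from both sides.

\begin{lemma}\label{crossing}
$\displaystyle \tfrac34\|A\|^2\le\sqrt K\,\|A\|+\frac{2d}N\,\Omega$.
\end{lemma}

\begin{proof}
Put $\theta=N/(2d)$, and let $Q$ be the spectral projection of $A$ for $[\theta,\infty)$. It commutes with $D$. By \eqref{basic},
\[ \tr(QA^2)\ge\|A\|^2-d\theta^2\ge\tfrac34\|A\|^2 . \]
On the other hand,
\[ \tr(QA^2)=\sum_{i,j}\langle x_i^*x_j,\,x_i^*Qx_j\rangle=\sum_{i,j}\|x_i^*Qx_j\|^2 . \]
Write $x_i^*x_j=[x_i^*,x_j]+x_jx_i^*$ in the first sum. The Cauchy--Schwarz inequality gives
\[ \tr(QA^2)\le\sqrt K\,\|A\|+\sum_r|\chi_r|,\qquad \chi_r=\sum_{i,j}\tr(x_j^*QP_r\,x_ix_jx_i^*). \]

Fix $r$, and put $y_i=QP_rx_i$ and $z_i=R_rx_i$. As $1<w_i\le2$, we have $y_i=y_iR_r$. Therefore $\chi_r=\sum_{i,j}\tr(y_j^*y_iz_jz_i^*)$. In an orthonormal basis of $E$ define
\[ Z_{abce}=\sum_i(y_i)_{ab}\,\overline{(z_i)_{ce}} . \]
Then $\chi_r=\sum_{a,b,c,e}Z_{abce}\overline{Z_{acbe}}$, and so
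\[ |\chi_r|\le\sum_{a,b,c,e}|Z_{abce}|^2=\sum_{i,j}\tr(y_i^*y_j)\tr(z_j^*z_i)=\tr\bigl(G(QP_r)G(R_r)\bigr). \]
Since $QP_r\le\theta^{-1}P_rA$, it follows that $\sum_r|\chi_r|\le\Omega/\theta$.
\end{proof}

\begin{lemma}\label{monotone}
$\Omega\le12\sqrt K\,\|A\|$.
\end{lemma}

\begin{proof}
The matrices $C_r=\sum_{s\le r}G(R_s)$ increase with $r$ and satisfy $0\le C_r\le2$. For a family $X=(X_{ik})_{1\le i,k\le N}$ of operators put
\[ q(X)=\sum_k\sum_r\sum_{i,j}(C_r)_{ji}\,\tr(X_{ik}^*P_rX_{jk}),\qquad \|X\|^2=\sum_{i,k}\|X_{ik}\|^2 . \]
This is a Hermitian form with $0\le q(X)\le2\|X\|^2$. Hence
\[ |q(X)-q(X')|\le2\,\|X-X'\|\,(\|X\|+\|X'\|). \]
We apply $q$ to four families, whose $(i,k)$ entries are as indicated:
\[ q_1=q(x_kx_i),\qquad q_2=q(x_ix_k),\qquad q_3=q(x_ix_k^*),\qquad q_4=q(x_k^*x_i). \]
Their squared norms are $\tr(AB)$, $\tr(AB)$, $\tr B^2$ and $\tr A^2$. Each of these is at most $\|A\|^2$. By \eqref{basic} and the definition of $K$,
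\begin{equation}\label{e1}
 |q_1-q_2|\le4\sqrt K\,\|A\|,\qquad |q_3-q_4|\le4\sqrt K\,\|A\| .
\end{equation}

Next define
\[ Y=\sum_{r,i,j}(C_r)_{ji}\,x_i^*P_rx_j,\qquad Y'=\sum_{r,i,j}(C_r)_{ji}\,P_rx_jx_i^*P_r . \]
From $0\le C_r\le2$ we get $0\le Y\le2B$ and $0\le Y'\le2A$. So both have norm at most $2\|A\|$. We have $q_2=\tr(YA)$ and $q_3=\tr(YB)$. For an operator $S$ commuting with $D$ put
\[ \ell(S)=\sum_r\tr\bigl(C_r\,G(P_rS)\bigr)=\tr(Y'S). \]
Since $\|A-B\|\le\sqrt K$, we obtain
\begin{equation}\label{e2}
 |q_2-q_3|\le2\sqrt K\,\|A\|,\qquad|\ell(A)-\ell(B)|\le2\sqrt K\,\|A\| .
\end{equation}

Finally we use that $C_r$ increases. Let $\pi_\lambda$ be the projection onto the $\lambda$-eigenspace of $D$. The operator $x_k$ raises $\lambda$ by $w_k>1$, and $x_k^*$ lowers it by the same amount. Thus
\begin{align*}
 q_1&=\sum_{k,\lambda}\tr\bigl(C_{\lfloor\lambda+w_k\rfloor}\,G(\pi_\lambda x_k^*x_k)\bigr)\ \ge\ \ell(B),\\
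 q_4&=\sum_{k,\lambda}\tr\bigl(C_{\lfloor\lambda-w_k\rfloor}\,G(\pi_\lambda x_kx_k^*)\bigr)\ \le\ \sum_r\tr\bigl(C_{r-1}G(P_rA)\bigr)=\ell(A)-\Omega .
\end{align*}
Therefore $\Omega\le\bigl(\ell(A)-\ell(B)\bigr)+(q_1-q_4)$. The lemma follows from \eqref{e1} and \eqref{e2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
The two lemmas give $\frac34\|A\|\le\sqrt K\,(1+24d/N)$. Since $\|A\|\ge N/\sqrt d$, we conclude that $N^2\le\frac43\sqrt{Kd}\,(N+24d)$.
\end{proof}

\section{Ideals of small class}

\subsection{Counting the small weights}

\begin{proposition}\label{count}
Let $\fg\subseteq\End(E)$ be a Lie algebra of nilpotent endomorphisms, with $\dim\fg\le n$ and $\dim E\le d$. Let $F$ be the optimal filtration for $(n,d,\tau)$. Then $\|F\|^2\le d$, all weights $w_i$ of $\fg$ are positive, and
\[ \#\{i\mid w_i\le\tau\}\le660\,\tau n+90\sqrt{\tau nd}. \]
\end{proposition}

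\begin{proof}
The first two assertions are contained in Propositions~\ref{maximum} and~\ref{moment}. For $j\ge0$ put $t=2^{-j}\tau$, and let $N_j$ be the number of weights in $(t/2,t]$. Apply Propositions~\ref{upper} and~\ref{lower} to the corresponding basis elements of $\fh$. The first gives $\sqrt{Kd}\le6n\sqrt{\tau t}$. The second then gives
\[ N_j^2\le192\cdot2^{-j/2}\,\tau n\,(N_j+d). \]
Hence $N_j\le192\cdot2^{-j/2}\tau n+14\cdot2^{-j/4}\sqrt{\tau nd}$. Now sum over $j$.
\end{proof}

\subsection{Removing the extreme eigenvalues}

Proposition~\ref{count} controls the eigenvalues of the filtration only in the mean square. We treat the few large ones by iteration. The \emph{length} of a Lie algebra on a module is the least $r\ge0$ such that every product of $r$ of its elements acts as zero.

\begin{proof}[Proof of Theorem~\ref{ideals}]
Suppose first that $\fg$ is complex. Let $s\ge0$ be the least integer with $50^s\ge n/m$. Put
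\[ d_i=n/100^i,\qquad\tau_i=4^i/m . \]
For $i<s$ we have $4^i\le50^{i/2}<\sqrt{n/m}\le\sqrt m$. In particular $\tau_i\le1$.

We construct $\fg$-modules $E_0,\dots,E_s$, on which $\fg$ acts nilpotently, with $\dim E_i\le d_i$. Let $E_0$ be the adjoint module. Given $E_i$ with $i<s$, let $F$ be the optimal filtration of $E_i$ for the image of $\fg$ and the parameters $(n,d_i,\tau_i)$. All weights are positive, so $F$ consists of submodules. Write $F^{>10}=\bigcup_{\alpha>10}F^\alpha$, and put
\[ E_{i+1}=F^{>10}\oplus E_i/F^{-10}. \]
Since $\|F\|^2\le d_i$, this module has dimension at most $d_{i+1}$.

Let $\fb_i\subseteq\fg$ consist of the elements which act on $E_i$ with weight greater than $\tau_i$. It is an ideal, and its length on $F^{-10}/F^{>10}$ is at most $\lceil20/\tau_i\rceil\le21/\tau_i$. Put $\fa=\bigcap_{i<s}\fb_i$, with $\fa=\fg$ if $s=0$. By Proposition~\ref{count},
\[ \dim\fg/\fa\le\sum_{i<s}\Bigl(660\,\frac{4^in}{m}+90\,\frac{n}{5^i\sqrt m}\Bigr)\le\Bigl(660\cdot\frac43+90\cdot\frac54\Bigr)\frac n{\sqrt m}\le\frac{1000\,n}{\sqrt m}. \]
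Let $r_i$ be the length of $\fa$ on $E_i$. The chain $F^{>10}\subseteq F^{-10}\subseteq E_i$ shows that $r_i\le2r_{i+1}+21/\tau_i$. By Engel's theorem, $r_s\le d_s$. Thus
\[ r_0\le\sum_{i<s}\frac{21\,m}{2^i}+\frac n{50^s}\le43\,m . \]
Since $E_0$ is the adjoint module, the class of $\fa$ is at most $r_0$.

Every step of the construction is canonical. By the remark at the end of \S\ref{optimal} and induction on $i$, each semilinear automorphism of $\fg$ acts compatibly on all $E_i$ and preserves $\fa$. In particular, $\fa$ is characteristic.

Now let $\fg$ be defined over an arbitrary field $k$ of characteristic zero. Its structure constants lie in a finitely generated subfield $k_0$, which we embed in $\bbC$. This gives a $k_0$-form $\fg'$ of $\fg$. The ideal constructed above for $\fg'\otimes_{k_0}\bbC$ is invariant under $\Aut(\bbC/k_0)$. The fixed field of this group is $k_0$, so the ideal is defined over $k_0$. Extending scalars to $k$ preserves its class, its codimension and its invariance under the algebraic group of automorphisms.
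\end{proof}

Corollary~\ref{twothirds} is the case $m=n^{2/3}$.

\begin{remark}\label{sharp}
Let $\fg$ be the Lie algebra of strictly upper triangular $k\times k$ matrices, and let $\fa$ be an ideal of class at most $c$ and codimension $b$. After degenerating $\fa$ under the diagonal torus, we may assume that it is spanned by matrix units $e_{ij}$. Put $i_0=1$, and let $i_{\nu+1}$ be the least index with $e_{i_\nu i_{\nu+1}}\in\fa$, as long as one exists. There are at most $c$ such steps. They cut $\{1,\dots,k\}$ into at most $c+1$ intervals, and no matrix unit with both indices in one interval lies in $\fa$. So $b\ge k^2/(2c+2)-k/2$. Thus $b$ and $c$ cannot both be $o(\sqrt{\dim\fg})$.
\end{remark}

\section{Representations and affine manifolds}

\subsection{An equivariant quotient of the enveloping algebra}

\begin{proposition}\label{pbw}
Let $\fu$ be a nilpotent Lie algebra of dimension $n\ge1$ over a field $k$ of characteristic zero. Then the enveloping algebra $\cU$ of $\fu$ has an $\Aut(\fu)$-invariant quotient algebra $V$ with the following properties.
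\begin{itemize}
\item[i)] The map $\fu\to V$ is injective.
\item[ii)] $V=k\oplus V^1$, and there are $\Aut(\fu)$-invariant ideals $V^1\supseteq V^2\supseteq\cdots$ with $\fu\subseteq V^1$, $V^sV^t\subseteq V^{s+t}$, and $V^s=0$ for large $s$.
\item[iii)] $\dim V\le(n+1)^{2043\,n^{2/3}}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\fa$ be the ideal of Corollary~\ref{twothirds}, with class $c\le n$ and codimension $b$. Give a Lie monomial in $r$ elements of $\fu$, of which $j$ lie in $\fa$, the weight $r+nj$. Let $\fu^s$ be the span of the monomials of weight at least $s$. These are characteristic ideals with
\[ \fu^1=\fu,\qquad[\fu^s,\fu^t]\subseteq\fu^{s+t},\qquad\fa\subseteq\fu^{n+1}. \]
A monomial with $j\ge1$ entries in $\fa$ lies in the $j$-th term of the lower central series of $\fa$. So a nonzero monomial has $r\le n$ and $j\le c$. Hence $\fu^{W+1}=0$ for $W=n(c+1)$.

Let $\cU^s$ be the span of the products of elements of $\fu^{s_1},\dots,\fu^{s_r}$ with $s_1+\dots+s_r\ge s$. Choose a basis of $\fu$ adapted to the $\fu^s$. By the Poincar\'e--Birkhoff--Witt theorem, the ordered monomials of total weight at least $s$ form a basis of $\cU^s$. Put $V=\cU/\cU^{W+1}$, and let $V^s$ be the image of $\cU^s$. Then i) and ii) hold.

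It remains to count the ordered monomials of weight at most $W$. At most $b$ basis elements have weight at most $n$, and each of them has exponent at most $W$. The other basis elements have weight at least $n+1$, so their total degree is at most $c$. Therefore
\[ \dim V\le(W+1)^b(n+1)^c\le(n+1)^{2b+c}. \qedhere \]
\end{proof}

\subsection{Lie algebras}

\begin{proof}[Proof of Theorem~\ref{ado}]
A nilpotent Lie algebra acts faithfully by left multiplication on the algebra $V$ of Proposition~\ref{pbw}.

Now let $\fg$ be any complex Lie algebra of dimension $n$. We use Neretin's embedding theorem \cite{Neretin} in the form given in \cite[\S4.1]{BM}: $\fg$ embeds in a semidirect product $\fq\ltimes\fu$, where $\fq$ is the quotient of $\fg$ by its nilradical, and $\fu$ is nilpotent of the same dimension as the solvable radical of $\fg$. The algebra $\fq$ is reductive. So it has a faithful module $V'$ of dimension at most $n$, built from characters of its center and the adjoint module of its derived algebra. If $\fu=0$, we are done.

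Otherwise $\fq\ltimes\fu$ acts on $V$, with $\fq$ acting by derivations and $\fu$ by left multiplication. An element which annihilates $V'$ lies in $\fu$. If it also annihilates $1\in V$, it is zero. Hence $\mu(\fg)\le\dim V+n$. For real $\fg$, complexify and restrict scalars, which doubles the dimension.
\end{proof}

\subsection{Infra-solvmanifolds}

We recall the following from \cite[\S\S1--3]{Baues}. A torsion-free virtually polycyclic group $\Gamma$ of rank $n$ embeds in $\mathbf H_\bbQ$, where $\mathbf H$ is a linear algebraic group over $\bbQ$, and $\Gamma\cap\mathbf H_\bbZ$ has finite index in $\Gamma$. The unipotent radical $\mathbf U$ of $\mathbf H$ has dimension $n$ and contains its centralizer.

Choose a Levi decomposition $\mathbf H=\mathbf U\rtimes\mathbf T$ over $\bbQ$. Then $\mathbf T$ acts faithfully on $\mathbf U$, and $\Gamma$ acts on $U=\mathbf U_\bbR$ by $(u_0,t)\cdot u=u_0\,t(u)$. This action is free, properly discontinuous and cocompact. Every compact infra-solvmanifold with fundamental group $\Gamma$ is diffeomorphic to $M_\Gamma=\Gamma\backslash U$.

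\begin{proof}[Proof of Theorem~\ref{groups}]
Apply Proposition~\ref{pbw} to the Lie algebra $\fu$ of $\mathbf U$ over $\bbQ$, and put $N=\dim V$. The exponential series identifies $\mathbf U$ with a subgroup of $1+V^1$. The formula
\[ \rho(u,t)\,v=u\cdot t(v) \]
defines a representation of $\mathbf H$ on $V$ over $\bbQ$. It is faithful, since $\rho(u,t)1=u$ and $\mathbf T$ acts faithfully on $\fu\subseteq V$. An arithmetic subgroup preserves a lattice in every representation defined over $\bbQ$, see \cite[\S7]{Borel}. So a subgroup of finite index of $\Gamma$ preserves a lattice in $V$. The sum of its finitely many translates is a $\Gamma$-invariant lattice. This proves i).

Extend scalars to $\bbR$. The affine hyperplane $1+V^1$ is invariant under $\rho$ and has dimension $N-1$. Since $\mathbf T$ is reductive, there are $\mathbf T$-invariant decompositions
\[ \fu\cap V^s=(\fu\cap V^{s+1})\oplus\fu_s,\qquad V^s=V^{s+1}\oplus\fu_s\oplus\fc_s . \]
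Put $\fc=\bigoplus_s\fc_s$, and consider the map
\[ U\times\fc\longrightarrow1+V^1,\qquad(u,y)\longmapsto u\,(1+y). \]
The component of $u(1+y)-1$ in $\fu_s\oplus\fc_s$ equals that of $\log u+y$, plus a polynomial in the components of $\log u$ and $y$ of lower index. So the map is a polynomial diffeomorphism.

Under this map $\rho(u_0,t)$ corresponds to $(u,y)\mapsto(u_0\,t(u),\,t(y))$. On the first factor this is the action which defines $M_\Gamma$, and on the second factor it is linear. Hence $\Gamma$ acts freely and properly discontinuously on $1+V^1$, and the quotient is a vector bundle over $M_\Gamma$ with fibre $\fc$.
\end{proof}

\end{document}
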